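\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\newcommand{\A}{\mathbb A}
\newcommand{\HH}{\mathbb H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fz}{\mathfrak z}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\newcommand{\bm}{\mathbf m}
\newcommand{\bs}{\backslash}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\GU}{GU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{Thm}{Theorem}[section]
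\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\title[A local-global principle for unitary groups]{A local-global principle for degenerate Whittaker coefficients of unitary groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70; Secondary 11F30, 22E55}
\keywords{Degenerate Whittaker coefficients, nilpotent orbits, local-global principle}

\begin{document}
\begin{abstract}
We prove that a cuspidal representation of a unitary group over a number field has a nonzero Fourier coefficient along a rational nilpotent orbit if and only if its local components have the corresponding models, provided that the orbit has enough small Jordan blocks. The blocks can be arbitrarily large, and the representation is arbitrary. In fact, the automorphic functionals separate the points of the local Whittaker quotient at the non-split places. As an application, we construct nonzero Bessel and Fourier-Jacobi periods with prescribed local components.
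\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem about an automorphic representation is to decide which of its Fourier coefficients are nonzero. These coefficients are indexed by rational nilpotent orbits \cite{Gin,GGS17}, and they govern most integral representations of $L$-functions. For instance, the twisted doubling integrals \cite{CFGK,Cai} are built from a representation subject to a global condition on its degenerate Whittaker coefficients and to a local condition on its models. A nonzero global coefficient always gives a local model at every place. The converse is an arithmetic question, and it can fail: on the metaplectic cover of $\SL_2$ there is a further obstruction, a central $L$-value \cite{Wal}.

The orbits that occur are understood for the discrete spectrum of $\GL_n$ \cite{Gin,JL,GGS21}. For the regular orbit of a quasi-split unitary group, the converse follows from the descent method and the endoscopic classification \cite{GRS,Mok} (see \cite{GeRS} for small rank). At the other extreme, the theory of Howe and Li \cite{How,Li} controls the rank of the coefficients along a Siegel unipotent radical, but not their rational class. Gomez, Gourevitch and Sahi \cite{GGS17,GGS21} pass from one nonzero global coefficient to others. We know of no result that produces, from local information alone, a coefficient along a prescribed non-regular orbit with large Jordan blocks.

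The purpose of this article is to prove such a result for unitary groups. A nilpotent orbit $\cO$ of $\UU(V)$ is given by Hermitian spaces $T_1,\dots,T_k$, where $\dim T_j$ is the number of Jordan blocks of size $j$. Suppose that each of $T_1,\dots,T_{k-2}$ has dimension at least two and is indefinite at the non-split real places. We show that \emph{a cuspidal representation has a nonzero coefficient along $\cO$ if and only if it has an $\cO$-model at every non-split place}. Theorem \ref{thm:LG} gives this for a larger class of orbits, which we call ample. There is no assumption on the number field, on the group or on the representation. The case $k=2$ is a Hasse principle for the Fourier and Fourier-Jacobi coefficients of Hermitian cusp forms. When the Witt index is large, $k$ can be about $(\dim V)^{1/2}$.

There are two new ideas. The first is to prove a stronger statement, which is suited to induction: the automorphic functionals separate the points of the local Whittaker quotient. Here we translate only at places that split in the quadratic extension. These places impose no local conditions, and yet their Hecke operators are enough to separate the spectrum of $\UU(1,1)$. The second idea allows small blocks to be reused. The group $\UU(1,1)$ turns two blocks of size $k-1$ into blocks of sizes $k$ and $k-2$. We use the smaller block only to bound the kernel of the descent along the larger one, and then return it for the next step.

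Several of our tools are borrowed. We use the exchange of roots of \cite{GRS} and the deformation technique of \cite{GGS17}; Lemma \ref{lem:stages} is an automorphic analogue of reduction by stages for $W$-algebras \cite{GeJ}. Enlarging an orbit by means of an $\SL_2$ in its stabilizer is the method of \cite{JLS}. Fourier coefficients of Hermitian forms have been studied by reduction to one variable in \cite{AD}. That split places determine a representation is an observation of Ramakrishnan \cite{Ram}.

We do not settle the problem in general. The following cases remain.
\begin{enumerate}
\item Orbits without small blocks are not ample. This includes the rectangular orbits $(k^n)$ with $k\geq3$, and the subregular orbit when $\dim V\geq4$. The latter is tied to the non-vanishing of central $L$-values twisted by characters \cite{JZb}.
\item Our use of split places has no counterpart for symplectic, orthogonal or quaternionic groups. By \cite{Wal}, $L$-values must be expected to enter for such groups.
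\end{enumerate}

The article is arranged as follows. Sect. \ref{sec:prelim} introduces the orbits and the coefficients, and Sect. \ref{sec:main} states the main results. Sect. \ref{sec:U11} treats $\UU(1,1)$. In Sect. \ref{sec:stages} we compute coefficients in stages, and the induction is carried out in Sect. \ref{sec:induction}. Sect. \ref{sec:cons} contains some consequences.

\section{Preliminaries}\label{sec:prelim}

\subsection{Unitary groups}

Let $F$ be a number field with adele ring $\A$, and let $\psi$ be a nontrivial character of $F\bs\A$. Let $E/F$ be a quadratic field extension and $\eta$ the associated idele class character. Let $V$ be a non-degenerate Hermitian space over $E$ and $G=\UU(V)$. We identify the Lie algebra $\fg$, an $F$-vector space, with its dual by $\la x,y\ra=\mathrm{tr}(xy)$.

The following notation is used throughout.
\begin{itemize}
\item $[H]=H(F)\bs H(\A)$ for an algebraic group $H$ over $F$.
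\item $\cP$ is the set of all places of $F$, finite or infinite, that split in $E$.
\item $S$ is a nonempty finite set of non-split places, containing the Archimedean ones. The set of the remaining non-split places is $I$.
\item $H_S=H(F_S)$ and $H_\cP=H(\A_\cP)$. The adeles outside $S$ are denoted by $\A^S$.
\item $K^I$ is the product over $v\in I$ of the stabilizers in $G(F_v)$ of a fixed lattice. We say that $S$ is \emph{large} if $E/F$, $\psi$ and the finitely many algebraic data under discussion are unramified at all places in $I$.
\item $\cS([G])$ is the space of smooth functions on $[G]$, of arbitrary finite level, that decrease rapidly together with all their derivatives.
\item $\HH$ is the hyperbolic plane, and $\la b\ra$ is the Hermitian line with a vector of norm $b\in F^\times$.
\end{itemize}
Strong approximation for $\SU(V)$ and weak approximation for $\UU(1)$, which is compact at every non-split place, show that
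\begin{equation}\label{eq:dense}
G(F)G_\cP\ \text{ is dense in }\ G(\A).
\end{equation}

A Hermitian space is \emph{universal} if it represents every element of $F^\times$. By the Hasse-Minkowski theorem, this means that it has dimension at least two and is indefinite at each non-split real place.

\subsection{Nilpotent orbits}\label{sec:orbits}

Let $V_j$ be the irreducible representation of $\mathfrak{sl}_2$ on $E^j$, with a fixed invariant Hermitian form. An $\mathfrak{sl}_2$-triple $(e,h,f)$ in $\fg$ gives a decomposition $V=\bigoplus_jV_j\otimes T_j$. The isometry classes of the Hermitian spaces $T_j$ determine the $G(F)$-orbit $\cO$ of $f$, and the centralizer of the triple is $\prod_j\UU(T_j)$. We write $\cO=\bigoplus_j[j,T_j]$ and $[j,b]=[j,\la b\ra]$.

We have $V_2\otimes\la c\ra\simeq\HH$ for every $c\in F^\times$. For $k\geq2$, the Clebsch-Gordan formula gives
\[
V_{k-1}\otimes V_2\simeq (V_k\otimes\la\kappa\ra)\oplus(V_{k-2}\otimes\la\kappa'\ra),
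\]
with $\kappa,\kappa'\in F^\times$ depending only on $k$. Put $b^*=\kappa'b/\kappa$. Thus, if the orbit of $f_1$ has a summand $[k-1,\HH]$ and $b\in F^\times$, there is a nilpotent $f_2\in\mathrm{Lie}\UU(\HH)$ such that passing from $f_1$ to $f_1+f_2$ makes the replacement
\begin{equation}\label{eq:CG}
[k-1,\HH]\ \rightsquigarrow\ [k,b]\oplus[k-2,b^*].
\end{equation}
The last summand is absent if $k=2$.

\begin{Def}
An orbit \emph{specializes} to another one if the latter is reached by finitely many steps, possibly none, of the following kind: replace $f_1+f_2$ by $f_1$, where $f_1$ and $f_2$ belong to commuting $\mathfrak{sl}_2$-triples over $F$.
\end{Def}

For example, one may \emph{erase} a summand $[j,T]$, that is, replace it by $[1,V_j\otimes T]$. One may also reverse \eqref{eq:CG}.

\begin{Def}
The orbit $\bigoplus_j[j,T_j]$ is \emph{ample} if, for every $\ell\geq3$ with $T_\ell\neq0$, the orbit $\bigoplus_{j<\ell}[j,T_j]$ specializes to an orbit whose spaces $T_1,\dots,T_{\ell-2}$ are universal.
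\end{Def}

\begin{Rem}
An orbit whose largest block has size $k$ is ample in each of the following cases.
\begin{enumerate}[(a)]
\item $k\leq2$.
\item $T_1,\dots,T_{k-2}$ are universal.
\item All block sizes are congruent to $k$ modulo $2$, and $T_j$ has Witt index at least two for all such $j$ with $1\leq j\leq k-2$.
\end{enumerate}
In case (c), keep one hyperbolic plane in each $T_j$. A second plane supplies two lines, one for each neighboring size, and reversing \eqref{eq:CG} creates a hyperbolic plane in each missing size.
\end{Rem}

\subsection{Degenerate Whittaker coefficients}\label{sec:coeff}

By a \emph{pair} $(U,\xi)$ we mean a unipotent $F$-subgroup $U\subset G$ and a linear form $\xi$ on its Lie algebra $\fu$. Put $B_\xi(x,y)=\xi([x,y])$. A polarization is an $F$-subalgebra $\fn\subset\fu$ that is a maximal isotropic subspace for $B_\xi$. It defines a character $\psi_\xi(\exp x)=\psi(\xi(x))$ of $[N]$, where $N=\exp\fn$. Let $\omega$ be the representation of $U(\A)$ on the functions $\phi$ that satisfy $\phi(nu)=\psi_\xi(n)^{-1}\phi(u)$ and are Schwartz modulo $N(\A)$. Put
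\[
\theta_\phi(u)=\sum_{\gamma\in N(F)\bs U(F)}\phi(\gamma u).
\]
We write $\omega_v$, $\omega_S$, $\omega_\cP$ for the factors of $\omega$. For almost all $v$, the vectors in $\omega_v$ fixed by the integral points of $U$ are the multiples of a standard vector $\phi_v^0$. These data do not depend on $\fn$, up to isomorphism \cite{Moo}. We need this only for Heisenberg groups, where it follows from the Stone-von Neumann theorem and Poisson summation.

The \emph{neutral pair} of a triple $(e,h,f)$ consists of $\fu=\fg_{\geq1}$, the sum of the eigenspaces of $\mathrm{ad}\,h$ with positive eigenvalue, and $\xi=\la f,\cdot\ra$. Let $\cO$ be the orbit of $f$. A cuspidal representation $\pi$ has a \emph{nonzero $\cO$-coefficient} if
\[
\int_{[U]}\varphi(u)\theta_\phi(u)\,du\neq0
\]
for some $\varphi\in\pi$ and $\phi\in\omega$. Its component $\pi_v$ has an \emph{$\cO$-model} if there is a nonzero $U(F_v)$-invariant functional on $\pi_v\hot\omega_v$. These are the notions of \cite{MW,GGS17}. At Archimedean places, $\pi_v$ is the smooth Fr\'echet representation of moderate growth and functionals are continuous.

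For a neutral pair, $\omega$ and $\theta_\phi$ extend to $U\rtimes Z$, where $Z$ is the centralizer of the triple. Indeed, the odd part of $\fg$ is the space of $E$-linear maps from the sum of the even blocks to the sum of the odd blocks. This makes $\fg_1$ a skew-Hermitian space over $E$, on which $Z$ acts unitarily. We use the Weil representation, with a fixed splitting over the unitary group \cite[Sect. 3.1]{GR}.

\subsection{Separating pairs}

A \emph{module} for $G_S$ is an increasing union $M=\bigcup_{i\geq1}M_i$ of nuclear Fr\'echet spaces, with an action of $G_S$. We require that each $M_i$ is a smooth representation of moderate growth of the Archimedean factor \cite{dC}, and is fixed by an open subgroup of the non-Archimedean factor. Each element of $G_S$ must map $M_i$ continuously into some $M_{i'}$. Continuity, quotients and completed tensor products are understood step by step. If $S$ has no Archimedean place, the topologies can be ignored.

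\begin{Def}
An \emph{automorphic module} is a module $M$ with a family of continuous $G_S$-maps $\iota_\alpha:M\to\cS([G])^{K^I}$ whose kernels have zero intersection.
\end{Def}

Let $(U,\xi)$ be a pair. A \emph{local functional} is a continuous $U_S$-invariant functional on $M\hot\omega_S$. The \emph{global functionals} are
\[
\cF_{\alpha,g,\phi}(m\otimes\phi_S)=\int_{[U]}\iota_\alpha(m)(ug)\,\theta_{\phi_S\otimes\phi_I^0\otimes\phi}(u)\,du,\qquad g\in G_\cP,\quad\phi\in\omega_\cP.
\]

\begin{Def}
The pair $(U,\xi)$ is \emph{separating} if the following holds for all large $S$ and all automorphic modules $M$: an element of $M\hot\omega_S$ killed by every global functional is killed by every local functional.
\end{Def}

This property depends only on the $G(F)$-conjugacy class of the pair. We call a nilpotent element, or its orbit, separating if its neutral pair is. The zero orbit is separating by \eqref{eq:dense}.

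\section{The local-global principle}\label{sec:main}

Our main result is the following.

\begin{Thm}\label{thm:sep}
Every ample orbit is separating.
\end{Thm}

Its proof occupies the next three sections. We first deduce the local-global principle.

\begin{Thm}\label{thm:LG}
Let $\pi$ be an irreducible cuspidal automorphic representation of $\UU(V)(\A)$, and let $\cO$ be an ample orbit. The following are equivalent:
\begin{enumerate}[\normalfont(1)]
\item $\pi$ has a nonzero $\cO$-coefficient;
\item $\pi_v$ has an $\cO$-model for every place $v$;
\item $\pi_v$ has an $\cO$-model for every non-split place $v$.
\end{enumerate}
If they hold and $S$ is sufficiently large, the coefficient is nonzero on a vector fixed by $K^I$.
\end{Thm}

\begin{proof}
Fixing the vectors outside $v$ shows that (1) implies (2), and (2) implies (3). Assume (3). Choose a large $S$ such that $\pi$ has a nonzero vector $m^S$ outside $S$ fixed by $K^I$. Then $M=\pi_S$, with the single map $m\mapsto m\otimes m^S$, is an automorphic module. The product of the models at the places in $S$ is a nonzero local functional. By Theorem \ref{thm:sep}, some global functional is nonzero.
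\end{proof}

\section{The group $\UU(1,1)$}\label{sec:U11}

In Sect. \ref{sec:hecke} and \ref{sec:loc} we take $G=\UU(\HH)$. We realize it as the isometry group of the skew-Hermitian matrix $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, so that its derived group is $\SL_2$. Put
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad a(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad
W_c(\varphi)(g)=\int_{F\bs\A}\varphi(n(x)g)\psi(-cx)\,dx.
\]
The neutral pair of a nonzero orbit is conjugate to the one defining $W_b$, for some $b\in F^\times$. We fix $b$ and take $S$ so large that $b$ is a unit at the places in $I$.

\subsection{Hecke operators at split places}\label{sec:hecke}

\begin{Lem}\label{lem:hecke}
Let $\varphi\in\cS([G])^{K^I}$, and suppose that $W_b(\varphi)$ vanishes on $G_\cP$. Then
\[
W_c(\varphi)(a(t)g)=0
\]
for all $g\in G(\A^S)$, $c\in F^\times$ and $t\in F_S^\times$ with $ct^2=b$ in $F_S$.
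\end{Lem}

\begin{proof}
We first pass to $\GL_2$. By \eqref{eq:dense} for the center $\UU(1)$, the function $W_b(\varphi)$ vanishes on $\UU(1)(\A)G_\cP$. Expanding along the compact group $[\UU(1)]$, we may assume that $\varphi$ has a central character $\chi$. It is trivial at the places in $I$.

Let $C$ be the product of the unit groups of $E_v$ for $v\in I$. If $\gamma\in E^\times$, $z\in C$ and $\gamma z$ has norm one, then both $\gamma$ and $z$ have norm one. Hence $\chi$ extends to a unitary character $\tilde\chi$ of $E^\times\bs\A_E^\times$ that is trivial on $C$. Define a function on the similitude group $\GU(\HH)(\A)$ by
\[
\tilde\varphi(\gamma zg)=\tilde\chi(z)\varphi(g),\qquad \gamma\in\GU(\HH)(F),\ z\in\A_E^\times,\ g\in G(\A).
\]
By Hasse's norm theorem, this is well defined on the subgroup of index two where $\eta$ is trivial on the similitude factor. Extend it by zero and restrict it to $\GL_2(\A)$. The result is a smooth function on $[\GL_2]$ with a unitary central character, rapidly decreasing modulo the center together with its derivatives. It has the following properties:
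\begin{itemize}
\item it is spherical at every place in $I$;
\item $(\eta\circ\det)\tilde\varphi=\tilde\varphi$;
\item $W_b(\tilde\varphi)$ vanishes on $\GL_2(\A_\cP)$.
\end{itemize}
The last one holds because every element of $\A_\cP^\times$ is a norm. By Hilbert's Theorem 90, $G(\A^S)\subset(\A_E^S)^\times\GL_2(\A^S)$. So it suffices to prove the assertion for $\tilde\varphi$ and $g\in\GL_2(\A^S)$.

Next we use the spectral decomposition $\tilde\varphi=\int\tilde\varphi_\Pi\,d\Pi$ of \cite{GJ}. One-dimensional representations do not contribute to $W_c$ for $c\neq0$. The remaining $\Pi$ are cuspidal or are induced from two unitary idele class characters. They are irreducible, occur with multiplicity one, and have the same central character. Let $X$ be the set of those that have a nonzero vector of the level of $\tilde\varphi$. For $g\in\GL_2(\A_\cP)$,
\[
\mu_g=W_b(\tilde\varphi_\Pi)(g)\,d\Pi
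\]
is a finite complex measure on $X$, by Sobolev's lemma. It is invariant under $\Pi\mapsto\Pi\otimes\eta$, because $\tilde\varphi_{\Pi\otimes\eta}=(\eta\circ\det)\tilde\varphi_\Pi$ and $\eta(\det g)=1$.

We claim that the Satake parameters at almost all split places determine $\Pi\in X$ up to twist by $\eta$. Suppose that $\Pi$ and $\Pi'$ agree there, and consider the product of partial $L$-functions
\[
L_{\Pi,\Pi'}(s)=L(s,\Pi\times\Pi'^\vee)\,L(s,\Pi\times\Pi'^\vee\otimes\eta).
\]
Its Euler factors at split places are those of $L_{\Pi,\Pi}$. At an inert place the factor is
\[
\prod_{i,j}\bigl(1-(\alpha_i/\alpha'_j)^2q_v^{-2s}\bigr)^{-1},
\]
where the Satake parameters have absolute value between $q_v^{-7/64}$ and $q_v^{7/64}$ \cite{BB}. The product over the inert places therefore converges absolutely near $s=1$. By \cite{JS,Sha}, $L_{\Pi,\Pi}$ has a pole at $s=1$. Hence so does $L_{\Pi,\Pi'}$, and $\Pi$ shares a cuspidal constituent with $\Pi'$ or with $\Pi'\otimes\eta$. Since the central characters agree, $\Pi$ is isomorphic to one of them. This proves the claim.

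Spherical Hecke operators at the split finite places where $\tilde\varphi$ is unramified preserve the vanishing of $W_b$ on $\GL_2(\A_\cP)$. So $\mu_g$ kills all polynomials in these Hecke eigenvalues. By the Stone-Weierstrass theorem and the claim, the image of $\mu_g$ on the set of $\eta$-orbits in $X$ is zero. By invariance, $\mu_g=0$. Letting $g$ run over a countable dense set, we find that for almost every $\Pi$,
\begin{equation}\label{eq:Pi}
W_b(\tilde\varphi_\Pi)=0\quad\text{on }\GL_2(\A_\cP).
\end{equation}

Finally, fix such a $\Pi$. If $W_b$ is zero on $\Pi$, then so is $W_c$, by conjugation in $\GL_2(F)$. Otherwise, by uniqueness of Whittaker models, $W_b(\cdot)(1)$ is a product $\lambda_S\otimes\lambda_I\otimes\lambda_\cP$ of nonzero Whittaker functionals. The functional $\lambda_I$ is nonzero on the spherical vector, and $\Pi_\cP$ embeds in its Whittaker model. Thus \eqref{eq:Pi} gives $(\lambda_S\otimes1)\tilde\varphi_\Pi=0$. The functional $W_c(\cdot)(a(t)g)$ transforms under $n(x)$, $x\in F_S$, by $\psi(ct^2x)=\psi(bx)$. So it factors through $\lambda_S\otimes1$ and kills $\tilde\varphi_\Pi$. Integration over $\Pi$ completes the proof.
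\end{proof}

\subsection{Localization at $S$}\label{sec:loc}

\begin{Prop}\label{prop:U11}
Every orbit of $\UU(\HH)$ is separating.
\end{Prop}

\begin{proof}
Choose a small neighborhood $\Omega\subset F_S^\times$ of $b$ and an analytic function $t$ on $\Omega$ with $y\,t(y)^2=b$ and $t(b)=1$. Choose $\beta\in C_c^\infty(\Omega)$ with $\beta(b)=1$. For $m$ in a module $M$, put
\[
Qm=\int_{F_S}n(x)\left(\int_\Omega\beta(y)\psi(-xy)\,a(t(y))m\,dy\right)dx,
\]
with self-dual measures. The inner integral is a Schwartz function of $x$, so the outer one converges by moderate growth. If $\lambda$ is a continuous functional with $\lambda\circ n(x)=\psi(cx)\lambda$, then Fourier inversion gives
\begin{equation}\label{eq:Q}
\lambda(Qm)=\beta(c)\,\lambda(a(t(c))m),
\end{equation}
where the right-hand side is zero for $c\notin\Omega$.

Suppose that $M$ is automorphic and that the global functionals kill $m$. By \eqref{eq:Q} and Lemma \ref{lem:hecke}, $W_c(\iota_\alpha(Qm))$ vanishes on $G(\A^S)$ for every $c\in F$, including $c=0$. By Fourier expansion, $\iota_\alpha(Qm)$ vanishes on $G(\A^S)$, hence everywhere by \eqref{eq:dense}. This holds for all $\alpha$, so $Qm=0$. Now \eqref{eq:Q} with $c=b$ shows that every local functional kills $m$.
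\end{proof}

\subsection{Minimal orbits}

We return to a general group $G=\UU(V)$.

\begin{Prop}\label{prop:min}
Every orbit of the form $[2,b]\oplus[1,V']$ is separating.
\end{Prop}

\begin{proof}
Write $V=\HH\oplus V'$. The group $U$ of the neutral pair is a Heisenberg group. Its center $C$ is a maximal unipotent subgroup of $\UU(\HH)$. Let $M$ be an automorphic module. The restrictions to $[\UU(\HH)]$ of the functions $\iota_\alpha(m)(\,\cdot\,g)$, $g\in G_\cP$, make $M$ an automorphic module for $\UU(\HH)$; their kernels have zero intersection by \eqref{eq:dense}. By Proposition \ref{prop:U11}, the pair $(C,\xi)$ is separating in $G$.

Suppose that $\bm\in M\hot\omega_S$ is killed by the global functionals of $(U,\xi)$. Fix a unit vector $\phi'\in\omega_S$, and let $p:M\hot\omega_S\to M$ be the contraction with $\phi'$ under the inner product. Put
\[
m=\int_{C_S\bs U_S}p(u\bm)\,du,
\]
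using the cross-section $\exp\fg_1$ and the diagonal action. This converges because matrix coefficients of $\omega_S$ are Schwartz functions on $\fg_1(F_S)$. Schur orthogonality gives, with a suitable measure,
\begin{equation}\label{eq:schur}
\Lambda(m\otimes\phi'')=(\phi'',\phi')\,\Lambda(\bm)
\end{equation}
for every $\phi''\in\omega_S$ and every local functional $\Lambda$. In particular this applies to the global functionals.

Fix $\alpha$ and $g\in G_\cP$, and consider the function
\[
u\mapsto\int_{[C]}\iota_\alpha(m)(cug)\psi_\xi(c)^{-1}dc
\]
on $[U]$. It is determined by its integrals against the theta functions $\theta_\phi$. It is spherical at $I$, so only vectors with $\phi_I=\phi_I^0$ matter. These integrals vanish by \eqref{eq:schur}. Thus $m$ is killed by the global functionals of $(C,\xi)$, hence by its local functionals. One of these is $\Lambda(\,\cdot\otimes\phi')$. By \eqref{eq:schur}, $\Lambda(\bm)=0$.
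\end{proof}

\section{Coefficients in stages}\label{sec:stages}

\subsection{Exchange of roots}

\begin{Lem}\label{lem:exchange}
Let $(U,\xi)$ be a pair, and let $\fu'\subset\fu$ be a subalgebra that contains its orthogonal complement for $B_\xi$. Then $(U,\xi)$ is separating if and only if $(U',\xi)$ is. Moreover, the two pairs have isomorphic spaces of local functionals, place by place.
\end{Lem}

\begin{proof}
A polarization of $\fu'$ is also one of $\fu$. So we may assume that $U'=N$ is a polarization. Choose a polynomial cross-section $Y$ of $N\bs U$, and define
\[
R:M\hot\omega_S\to M,\qquad R(m\otimes\phi_S)=\int_{Y_S}\phi_S(y)\,ym\,dy.
\]
This map is surjective: it sends the function $y\mapsto\beta(y)y^{-1}m$ to $m$, if $\beta\in C_c^\infty(Y_S)$ has integral one. By Frobenius reciprocity \cite[Sect. 2.3]{GGS21}, $\lambda\mapsto\lambda\circ R$ is a bijection from the local functionals of $(N,\xi)$ to those of $(U,\xi)$. The same holds at a single place.

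Now unfold the theta function. The places in $I$ contribute a nonzero constant, which we normalize to be one, and we obtain
\[
\cF^U_{\alpha,g,\phi}(\bm)=\int_{Y_\cP}\phi(y)\,\cF^N_{\alpha,yg}(R\bm)\,dy.
\]
As $\phi$ is arbitrary, $\bm$ is killed by the global functionals of $U$ if and only if $R\bm$ is killed by those of $N$. The lemma follows.
\end{proof}

\subsection{Two commuting triples}

Let $(e_1,h_1,f_1)$ be a triple with centralizer $Z$, and let $G'$ be one of the factors $\UU(T_j)$ of $Z$. Let $(e_2,h_2,f_2)$ be a triple in $\fg'=\mathrm{Lie}\,G'$. Denote by $\fg_{i,j}$ the joint eigenspaces of $(h_1,h_2)$.

\begin{Def}
We say that $f_2$ is \emph{compatible} with $f_1$ if $i+j\leq0$ whenever $i<0$ and $\fg_{i,j}$ contains a nonzero element that commutes with $f_1$.
\end{Def}

\begin{Lem}\label{lem:compatible}
The element $f_2$ is compatible with $f_1$ in each of the following cases:
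\begin{enumerate}[\normalfont(1)]
\item $f_1\in[k,b]\oplus[1,V']$ with $k\geq2$, $G'=\UU(V')$, and the blocks of $f_2$ have size at most $k$;
\item $T_\ell=\HH$ and $G'=\UU(T_\ell)$ for some $\ell$.
\end{enumerate}
\end{Lem}

\begin{proof}
We work in $\fg\otimes E=\End(V)$. In case (1), a lowest weight vector with $i<0$ has components only in $\End(V_k)$, where $j=0$, and in $\Hom(V_k,V')\oplus\Hom(V',V_k)$, where $i=1-k$ and $j\leq k-1$. In case (2) we always have $j\leq2$. The value $j=2$ occurs only in $\End(V_\ell\otimes\HH)$, where $i$ is even.
\end{proof}

Let $U_1\subset G$ and $U_2\subset G'$ be the groups of the neutral pairs of $f_1$ and $f_2$, with representations $\omega_1$ and $\omega_2$. Here $f_2$ is viewed as a linear form on $\fg'$ through the trace form of $\fg$. The \emph{stage pair} is $(U_1U_2,f_1+f_2)$.

Its representation is $\omega_1\hot\omega_2$, where $U_2$ acts on $\omega_1$ by the Weil representation, and its theta functions are the products $\theta_{\phi_1}\theta_{\phi_2}$. To see this, polarize $U_1$ by
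\[
\bigoplus_{i\geq2}\fg_{i,j}\oplus\bigoplus_{j>0}\fg_{1,j}\oplus L,
\]
with $L$ Lagrangian in $\fg_{1,0}$. This subalgebra is normalized by $U_2$, and in this model the Weil representation of $U_2$ is the action by conjugation.

\begin{Lem}\label{lem:stages}
Suppose that $f_2$ is compatible with $f_1$. Then $f=f_1+f_2$ is separating if and only if the stage pair is. The two pairs have isomorphic spaces of local functionals, place by place.
\end{Lem}

\begin{proof}
Let $\fz=\mathrm{Lie}\,Z$, and let $\fm$ be its orthogonal complement for the trace form. For $0\leq t\leq1$, put
\[
\fm_t=\bigoplus_{i+tj\geq1}\fm_{i,j},\qquad \fu_t=\fm_t\oplus\mathrm{Lie}\,U_2.
\]
Note that $\mathrm{Lie}\,U_2$ is the part of $\fz$ with $j\geq1$. So $\fu_t$ is the sum of $\mathrm{Lie}\,U_2$ and all $\fg_{i,j}$ with $i+tj\geq1$, and it is a nilpotent subalgebra. For $t=0$ we get the stage pair, and for $t=1$ the neutral pair of $f$. There are finitely many distinct $\fu_t$. By Lemma \ref{lem:exchange}, it suffices to show that for $t'$ close to $t$, the subalgebra $\fu_{t'}$ lies in $\fu_t$ and contains its orthogonal complement there. Since $\fm$ and $\fz$ are orthogonal for $B_f$, we may replace $\fu$ by $\fm$.

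The form $B_{f_1}$ pairs $\fm_{i,j}$ with $\fm_{2-i,-j}$, and $B_{f_2}$ pairs it with $\fm_{-i,2-j}$. Hence the part of $\fm_t$ with $i+tj>1$ lies in the radical of $B_f$ on $\fm_t$. Let $\fw$ be the part with $i+tj=1$, graded by $j$. The radical of $B_{f_1}$ on $\fw$ consists of the elements that commute with $f_1$. A nonzero homogeneous element of $\fm$ that commutes with $f_1$ has $i<0$. By compatibility it satisfies
\[
i+tj=(1-t)i+t(i+j)\leq0,
\]
so it is not in $\fw$. Thus $B_{f_1}$ is non-degenerate on $\fw$, and $\dim\fw_{>0}=\dim\fw_{<0}$.

Passing from $\fm_t$ to $\fm_{t'}$ replaces $\fw$ by $\fw_{\geq0}$ if $t'>t$, and by $\fw_{\leq0}$ if $t'<t$. If $t<1$, then $B_{f_2}$ vanishes on $\fw$, and the orthogonal complements of these two spaces are $\fw_{>0}$ and $\fw_{<0}$.

If $t=1$, only $t'<t$ occurs. The form $B_f$ is non-degenerate on the $1$-eigenspace of $h_1+h_2$, hence on $\fw$. The space $\fw_{<0}$ is orthogonal to $\fw_{\leq0}$ for both $B_{f_1}$ and $B_{f_2}$. Counting dimensions, it is the whole orthogonal complement. This completes the proof.
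\end{proof}

\subsection{Specialization}

\begin{Lem}\label{lem:special}
Suppose that $f$ specializes to $f'$, and let $\omega,\omega'$ belong to their neutral pairs. Let $M$ be a module and $A\subset M$ a $G_S$-stable subspace. If all local functionals for $f'$ vanish on $A\otimes\omega'_S$, then all local functionals for $f$ vanish on $A\otimes\omega_S$.
\end{Lem}

\begin{proof}
Let $\cW_f$ be the Schwartz induction of $\omega_v$ to $G(F_v)$. We use \cite[Theorem A]{GGS17} in the following form: if $f'$ lies in the closure of the orbit of $f$ under the centralizer of $h$ in $G(F_v)$, then there is an equivariant epimorphism $\cW_{f'}\to\cW_f$.

It suffices to treat one step $f=f'+f''$, $h=h'+h''$. The one-parameter subgroup attached to $h''$ centralizes $h$, fixes $f'$ and contracts $f''$ to zero. So the epimorphism exists at each place. Take the product over $v\in S$, and keep the notation.

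By Frobenius reciprocity \cite[Sect. 2.3]{GGS21}, applied one place at a time, the formula
\[
(m,\Phi)\mapsto\int_{U_S\bs G_S}\Lambda(gm\otimes\Phi(g))\,dg
\]
identifies the local functionals $\Lambda$ for $f$ with the continuous invariant bilinear forms on $M\times\cW_f$. As $A$ is stable, $\Lambda$ vanishes on $A\otimes\omega_S$ if and only if the form vanishes on $A\times\cW_f$. The same holds for $f'$. Pulling the form back to $M\times\cW_{f'}$ proves the lemma.
\end{proof}

Note that all functionals in this lemma are defined on the whole of $M$. We never extend a functional from a submodule, so no exactness is needed at the real places.

\subsection{The kernel of the descent}\label{sec:descent}

Keep $f_1$ and $G'$ as above. Let $M$ be an automorphic module, and put $\widetilde M=M\hot\omega_{1,S}$. It carries an action of $U_{1,S}\rtimes G'_S$. For $g\in G_\cP$ and $\phi\in\omega_{1,\cP}$, define the \emph{descent}
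\[
D_{\alpha,g,\phi}(m\otimes\phi_S)(z)=\int_{[U_1]}\iota_\alpha(m)(uzg)\,\theta_{\phi_S\otimes\phi_I^0\otimes\phi}(uz)\,du,\qquad z\in[G'].
\]
The group $U_1G'$ has no nontrivial $F$-rational character. By Chevalley's theorem it is the stabilizer of a vector in a rational representation of $G$. So the height on $[G]$ restricts to a height on $[U_1G']$ \cite[Appendix A]{BP}. Theta functions have moderate growth, and it follows that $D_{\alpha,g,\phi}$ is a continuous map $\widetilde M\to\cS([G'])$. It is $U_{1,S}$-invariant and $G'_S$-equivariant, and its image is spherical at $I$.

Let $A\subset\widetilde M$ be the intersection of the kernels of all descents. Then $M'=\widetilde M/A$, with the maps $D_{\alpha,g,\phi}$, is an automorphic module for $G'$.

For a nilpotent $f_2\in\fg'$, the global functionals of the stage pair are obtained by integrating the descents against $\theta_{\phi_2}$ over $[U_2]$. Translation of a descent by an element of $G'_\cP$ only changes $g$ and $\phi$. Therefore
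\begin{equation}\label{eq:factor}
\parbox{0.82\textwidth}{an element of $\widetilde M\hot\omega_{2,S}$ is killed by the global functionals of the stage pair if and only if its image in $M'\hot\omega_{2,S}$ is killed by the global functionals of $f_2$.}
\end{equation}

\begin{Prop}\label{prop:descent}
Let $f_2,f_3\in\fg'$ be nilpotent elements compatible with $f_1$. Assume that
\begin{enumerate}[\normalfont(1)]
\item $f_2$ specializes to $f_3$ in $G'$;
\item $f_2$ is separating in $G'$;
\item $f_1+f_3$ is separating in $G$.
\end{enumerate}
Then $f_1+f_2$ is separating in $G$.
\end{Prop}

\begin{proof}
By Lemma \ref{lem:stages} we may work with the stage pairs of $f_2$ and $f_3$. Let $M_1$ be the quotient of $\widetilde M$ by the common kernel of its continuous $U_{1,S}$-invariant functionals. It is a module for $G'_S$. For $r=2,3$, the local functionals of the stage pair of $f_r$ are exactly the local functionals for $f_r$ on $M_1$.

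The space $A\otimes\omega_{3,S}$ is killed by all global functionals of the stage pair of $f_3$. By (3), it is killed by all its local functionals. Apply Lemma \ref{lem:special} to the image of $A$ in $M_1$. By (1), every local functional $\Lambda$ of the stage pair of $f_2$ kills $A\otimes\omega_{2,S}$. So $\Lambda$ comes from a local functional for $f_2$ on $M'$.

Now suppose that $\bm\in\widetilde M\hot\omega_{2,S}$ is killed by the global functionals of this stage pair. By \eqref{eq:factor} and (2), its image in $M'\hot\omega_{2,S}$ is killed by all local functionals for $f_2$. Hence $\Lambda(\bm)=0$.
\end{proof}

One may always take $f_3=0$. In that case (1) is automatic, and (3) says that $f_1$ is separating.

\section{Proof of Theorem \ref{thm:sep}}\label{sec:induction}

Let $\cO$ be ample, with largest block of size $k$. We argue for all Hermitian spaces at once, by induction on $k$ and, for fixed $k$, on $\dim T_k$. If $k\leq1$, the orbit is zero. Otherwise write
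\[
\cO=[k,b]\oplus\cO',
\]
where $\cO'$ is an orbit of $G'=\UU(V')$. It is ample, hence separating by induction. Let $f_1\in[k,b]\oplus[1,V']$, and let $f_2\in\fg'$ belong to $\cO'$.

If $k=2$, then $f_1$ is separating by Proposition \ref{prop:min}. Lemma \ref{lem:compatible}(1) and Proposition \ref{prop:descent}, with $f_3=0$, show that $\cO$ is separating. From now on $k\geq3$, and we proceed in three steps.
\begin{enumerate}
\item We specialize $\cO'$ to an auxiliary orbit $\cR$.
\item We obtain $[k,b]\oplus\cR$ from an ample orbit with smaller blocks by means of $\UU(1,1)$.
\item We replace $\cR$ by $\cO'$ again.
\end{enumerate}

\subsection{The auxiliary orbit}

Erase the blocks of size $k$ in $\cO'$. Since $\cO$ is ample, we can specialize further until $T_1,\dots,T_{k-2}$ are universal. In particular, we may then write $T_{k-2}=\la b^*\ra\oplus T'$. Erase $[k-2,T']$ and all blocks of size greater than $k-2$. Erasing only enlarges $T_1$, and has no effect on blocks of size one. Thus $\cO'$ specializes to
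\[
\cR=[k-2,b^*]\oplus\cR_1,
\]
where the blocks of $\cR_1$ have size at most $\max(k-3,1)$, and its spaces $T_1,\dots,T_{k-3}$ are universal.

\subsection{Creating a block of size $k$}

Consider the orbit $[k-1,\HH]\oplus\cR_1$ of $G$. Its largest block has size $k-1$, and its spaces $T_1,\dots,T_{k-3}$ are universal. So it is ample, and it is separating by induction.

The group $\UU(\HH)$ is a factor of the centralizer of its triple. Every nilpotent element of $\mathrm{Lie}\UU(\HH)$ is compatible with it by Lemma \ref{lem:compatible}(2), and is separating in $\UU(\HH)$ by Proposition \ref{prop:U11}. We apply Proposition \ref{prop:descent} to this orbit and this factor, with $f_3=0$, choosing the nilpotent element as in \eqref{eq:CG}. It follows that
\[
[k,b]\oplus[k-2,b^*]\oplus\cR_1=[k,b]\oplus\cR
\]
is separating.

\subsection{Finishing the induction}

Return to $f_1$, $f_2$ and $G'=\UU(V')$, and choose $f_3\in\fg'$ in $\cR$. Both $f_2$ and $f_3$ are compatible with $f_1$, by Lemma \ref{lem:compatible}(1). We have shown that $f_2$ specializes to $f_3$, that $f_2$ is separating in $G'$, and that $f_1+f_3$ is separating in $G$. By Proposition \ref{prop:descent}, $f_1+f_2$ is separating. Only finitely many auxiliary data were chosen, so one large $S$ serves for all of them. This proves Theorem \ref{thm:sep}. \qed

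\section{Some consequences}\label{sec:cons}

In this section $\pi$ is an irreducible cuspidal automorphic representation of $G(\A)$.

\subsection{Fourier coefficients}

For $V=\HH^n$ and the orbit $[2,T]$, the neutral pair consists of the Siegel unipotent radical and the character attached to a Hermitian matrix. Every non-degenerate Hermitian matrix arises in this way. Theorem \ref{thm:LG} gives the following.

\begin{Cor}
Let $G=\UU(\HH^n)$, and let $T$ be a non-degenerate Hermitian matrix of size $n$ over $E$. The $T$-th Fourier coefficient of $\pi$ is nonzero if and only if $\pi_v$ has a $T$-model at every non-split place $v$.
\end{Cor}

The theorem also determines maximal orbits, and thereby restricts the local components of cusp forms.

\begin{Cor}
Let $\cO=\bigoplus_j[j,T_j]$ be ample, and suppose that $\pi_v$ has an $\cO$-model at every non-split place. Suppose also that, at one place $w$, no orbit with a strictly larger partition supports a model of $\pi_w$. Then $\cO$ is maximal among the orbits that support a nonzero coefficient of $\pi$, and every $T_j$ is anisotropic.
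\end{Cor}

\begin{proof}
The $\cO$-coefficient is nonzero by Theorem \ref{thm:LG}, and a nonzero coefficient along a larger orbit would give a model at $w$. By \cite[Sect. 8]{GGS21}, a maximal orbit of a cuspidal representation meets no proper Levi subalgebra defined over $F$. For unitary groups, this says that all the $T_j$ are anisotropic.
\end{proof}

\subsection{Periods with prescribed local components}

The next result uses the full strength of Theorem \ref{thm:sep}. Let $\cO=[k,b]\oplus\cO'$ be ample, with largest block of size $k\geq2$. Take $f_1\in[k,b]\oplus[1,V']$ and $G'=\UU(V')$. The descents of Sect. \ref{sec:descent} are Bessel coefficients if $k$ is odd, and Fourier-Jacobi coefficients if $k$ is even.

\begin{Thm}
Let $\Sigma$ be a nonempty finite set of non-split finite places. For $v\in\Sigma$, let $\sigma_v$ be an irreducible supercuspidal representation of $G'(F_v)$ that has an $\cO'$-model and is a quotient of $(\pi_v\otimes\omega_{1,v})_{U_1(F_v)}$. Assume that $\pi_v$ has an $\cO$-model at the other non-split places.

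Then, for every sufficiently large $S\supset\Sigma$, there is an irreducible cuspidal representation $\sigma$ of $G'(\A)$ that has the components $\sigma_v$ for $v\in\Sigma$, is spherical at all non-split places outside $S$, and is not orthogonal to the descent of $\pi$.
\end{Thm}

\begin{proof}
Take $M=\pi_S$ as in the proof of Theorem \ref{thm:LG}, and $f_2\in\cO'$. At $v\in\Sigma$, compose the quotient map to $\sigma_v$ with an $\cO'$-model. At the other places in $S$, Lemma \ref{lem:stages} provides a nonzero functional for the stage pair. The product is a nonzero local functional $\Lambda$ of the stage pair.

The center of $G'(F_v)$ is compact for $v\in\Sigma$. So the $\bigotimes_{v\in\Sigma}\sigma_v$-isotypic part of $\widetilde M$ is the image of a functorial projector $\varepsilon$, and $\Lambda\circ\varepsilon=\Lambda$. By Theorem \ref{thm:sep} and Lemma \ref{lem:stages}, $\Lambda$ kills $A\otimes\omega_{2,S}$. Hence $\varepsilon\widetilde M\not\subset A$.

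Thus some descent of $\pi$ is nonzero, spherical at $I$, and isotypic of type $\sigma_v$ at each $v\in\Sigma$. It is cuspidal, because the $\sigma_v$ are supercuspidal. Any irreducible cuspidal representation to which it is not orthogonal has the required properties.
\end{proof}

\begin{Rem}
Suppose that $k$ is odd and that $\pi$ and $\sigma$ have generic Arthur parameters. A nonzero Bessel period then implies $L(\frac12,\pi\times\sigma^\vee)\neq0$, by the direction of the Gan-Gross-Prasad conjecture proved in \cite{JZa}.
\end{Rem}

\end{document}
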